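\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}{\mathrm{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Var}{Var}

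\title{Optimal region and optimal rate of convergence to equilibrium\\ for the $d$-dimensional East model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $d$-dimensional East model is a kinetically constrained model of the liquid-glass transition. Mar\^ech\'e proved that at time $t$ it is exponentially close to equilibrium in a box with side of order $t^{1/d}$. We show, in every dimension and at every density, that there is a convex set $K$ such that exponential convergence holds in $(1-\eps)tK$ and fails outside $(1+\eps)tK$. The largest cube for which it holds has side $(v-o(1))t$, where $v$ is the front velocity of the one-dimensional model. For local functions we find the optimal rate, which is the one-dimensional spectral gap. As consequences we obtain the shape theorem conjectured by Couzini\'e and Martinelli, and cutoff in boxes under any ergodic boundary condition, with an explicit profile for the minimal one.
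\end{abstract}

\section{Introduction}

In a kinetically constrained model (KCM), every site of a lattice carries a spin 0 or 1, which is resampled at rate one from a Bernoulli law of parameter $p$ provided that there are enough zeros nearby. These models come from the physics of glasses; we refer to \cite{HT} for a general account. Their equilibrium is a product measure. However, they have blocked configurations and are not attractive, so little is known about their evolution from a non-equilibrium state.

The best understood example is the East model on $\Z$ \cite{JE}, where a site needs a zero on its left. It has a positive spectral gap $\gamma$ \cite{AD,CMRT} and relaxes exponentially fast out of equilibrium \cite{CMST}. Its rightmost zero has a velocity $v>0$ \cite{Blondel} and Gaussian fluctuations, which gives cutoff on intervals \cite{GLM}.

In the East model on $\Z^d$ \cite{BG}, a site $x$ needs a zero at one of the $x-e_i$. Chleboun, Faggionato and Martinelli \cite{CFM15} proved stretched exponential relaxation, and showed that the mixing time of a box is of the order of its side (see \cite{Chleboun} for general oriented KCMs). Mar\^ech\'e \cite{Mareche} obtained exponential relaxation, with an unspecified rate, for functions supported in a box of side $\chi t^{1/d}$. The estimates of these works also show that a single site at distance $\chi t$ from a zero is updated before time $t$ with high probability if $\chi$ is small \cite{CaM}. Couzini\'e and Martinelli \cite{CoM} conjectured that the front has a velocity in each direction and a limit shape. They computed the logarithmic asymptotics of the upper and lower velocities as $p\to1$, and proved equilibrium in a corresponding region of linear size. Cutoff, with window $L^{2/3}$ in a box of side $L$ with the minimal boundary condition, is known for $p$ close to 1 \cite{CoM}, and for $p$ close to 0 under a condition on oriented percolation thresholds \cite{CaM}. Recently, Lin and Smith \cite{LS} proved a shape theorem and cutoff for the North-East model, in which both neighbours must be at zero. They use an exact last-passage recursion for the first update times, which is specific to that constraint.

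In this article we determine, for all $d$ and $p$, the region in which the theorem of \cite{Mareche} holds, as well as the optimal rate for local functions. We also prove the conjectures of \cite{CoM}, and cutoff with no restriction on $p$, $d$ or the ergodic boundary condition.

Our starting point is that, although the dynamics is not attractive, the \emph{law} of the first update time of a site is monotone in the boundary condition if the initial configuration has no zero. We get this from a duality with centred monomials. Dualities of this type are classical \cite{SL}; see \cite{MST} for their use for one-spin facilitated models. G{\l}uchowski and Menz \cite{GM} have used the positivity of centred moments as a substitute for attractiveness in order to study the East model with noise. We combine this monotonicity with two comparisons with the one-dimensional model. The first is a variant of the distinguished zero argument of \cite{AD,CFM15}. The second shows that the diagonal is reached faster than the axes; the role of such an inequality for cutoff was identified in \cite{CoM,CaM}. The remaining arguments are adapted from first-passage percolation, and are credited where they appear.

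Section \ref{sec_results} contains the notations and the statements. The theorems are proved in Section \ref{sec_thm} and the corollaries in Section \ref{sec_cor}.

\section{Notations and results}\label{sec_results}

Let $d\ge1$, $p\in\,]0,1[$ and $q=1-p$. All constants may depend on $p$ and $d$, and $c,C$ denote positive constants whose values can change. We set $\N=\{0,1,\dots\}$, write $e_1,\dots,e_d$ for the canonical basis and $|x|=\sum_i|x_i|$. We write $x\le y$ if $x_i\le y_i$ for all $i$, and $x<y$ if moreover $x\ne y$. The box $\{z\in\Z^d: x\le z\le y\}$ is denoted by $[x,y]$. The $x-e_i$ are the \emph{lower neighbours} of $x$ and the $x+e_i$ its \emph{upper neighbours}.

Let $\Lambda$ be $\Z^d$, $\N^d$ or a box. The spins outside $\Lambda$ are frozen, and form the \emph{boundary condition}. A site of $\Lambda$ is \emph{free} if one of its lower neighbours is at zero. Each $x\in\Lambda$ has a \emph{clock} $\Pi_x$, which is a Poisson process of rate 1, and each ring carries a \emph{coin} with law Bernoulli$(p)$; all of these are independent. When the clock of a free site rings, the site is \emph{updated}: its spin takes the value of the coin. This defines the East dynamics $(\eta_t)_{t\ge0}$, whose law from the configuration $\eta$ is denoted by $\PP_\eta$. The product Bernoulli$(p)$ measure $\mu$ is reversible. If no domain is mentioned, $\Lambda=\Z^d$.

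We denote by $\tau_x$ the time of the first update at $x$. For finite $V\subset\Lambda$, $\Delta_t(\eta,V)$ is the total variation distance between the restrictions to $V$ of $\mu$ and of the law of $\eta_t$ under $\PP_\eta$. The configuration $\one$ has only ones, and $\eta^*$ has a single zero, at the origin. In $\N^d$ or in a box $[0,x]$, the \emph{minimal boundary condition} has a single zero, at $-e_1$; it makes the origin free at all times. We write $\theta_x$ for the time $\tau_x$ in the dynamics on $\N^d$ with minimal boundary condition started from $\one$.

We use two results on the East model on $\Z$. Its spectral gap $\gamma$ is positive \cite{AD,CMRT}. Under $\PP_{\eta^*}$, the position $X_t$ of the rightmost zero satisfies, for some $v>0$ and $\sigma_*\ge0$ \cite{Blondel,GLM},
\begin{equation}\label{eq_GLM}
(X_t-vt)/\sqrt t\ \longrightarrow\ \mathcal N(0,\sigma_*^2)\quad\text{in law}.
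\end{equation}

Following \cite{Mareche}, we set $\Lambda(r)=\{0,\dots,\lfloor r\rfloor\}^d\setminus\{0\}$ and consider initial laws $\nu$ such that
\[
(\mathcal C):\quad \exists\,a,b>0,\ \forall\,\ell\ge0,\quad \nu\big(\eta\equiv1\text{ on }\{-\lfloor\ell\rfloor,\dots,0\}^d\big)\le be^{-a\ell}.
\]
This includes $\delta_\eta$ whenever $\eta$ has a zero in $(-\N)^d$, and the product Bernoulli$(p')$ laws with $p'<1$. The main theorem of \cite{Mareche} is inequality \eqref{eq_main} below for $f$ depending only on the spins in $\Lambda(\chi t^{1/d})$, for some $\chi>0$. Our main result is the following.

\begin{theorem}\label{thm_main}
There is a compact convex set $K\subset\R_+^d$, depending only on $p$ and $d$, such that the following holds for any $\eps\in\,]0,1[$.
\begin{enumerate}
\item[(i)] If $\nu$ satisfies $(\mathcal C)$, there are $c_1,C_1>0$, depending on $\nu$ and $\eps$, such that for any $t\ge0$ and any $f$ depending only on the spins in $(1-\eps)tK\setminus\{0\}$,
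\begin{equation}\label{eq_main}
\int\big|\E_\eta(f(\eta_t))-\mu(f)\big|\,\mathrm d\nu(\eta)\le C_1\|f\|_\infty e^{-c_1t}.
\end{equation}
\item[(ii)] Under $\PP_{\eta^*}$, the probability that some site outside $(1+\eps)tK$ is updated before time $t$ decays exponentially in $t$.
\item[(iii)] $K$ contains $[0,v]^d$, and its intersection with the $i$-th axis is $[0,v]e_i$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (ii), \eqref{eq_main} fails for $\nu=\delta_{\eta^*}$ as soon as $f$ is the spin of a site outside $(1+\eps)tK$. In particular, in every dimension, $\Lambda(\chi t^{1/d})$ can be replaced by $\Lambda(\chi t)$ for every $\chi<v$ and for no $\chi>v$.
\end{remark}

For a fixed support we can also identify the best rate.

\begin{theorem}\label{thm_rate}
If $\eta(y)=0$ and $V$ is a finite set of sites $x>y$, then for any $t\ge0$,
\[
\Delta_t(\eta,V)\le\sum_{x\in V}\PP_\eta(\tau_x>t)\le e^{-\gamma t}\sum_{x\in V}p^{1-|x-y|}.
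\]
Moreover, for any $\gamma'>\gamma$ there is $x>0$ such that $e^{\gamma't}\Delta_t(\eta^*,\{x\})$ is unbounded.
\end{theorem}

Theorem \ref{thm_main} comes from a description of the first update times that is valid for any initial configuration.

\begin{theorem}\label{thm_times}
There is a continuous, convex and positively homogeneous function $g$ on $\R_+^d$, symmetric in the coordinates, such that
\[
c|u|\le g(u)\le \tfrac1v\max_iu_i,\qquad g(e_1)=\tfrac1v,\qquad g(e_1+\dots+e_k)<\tfrac1v\quad(2\le k\le d),
\]
and with the following property. Set $g_\eta(x)=\inf\{g(x-z):z\le x,\ z\text{ free in }\eta\}$. For any $\eps>0$ there are $c_2,C_2>0$ such that, for any domain and boundary condition, any $\eta$ and $x$ with $g_\eta(x)<\infty$, and any $r\ge0$,
\[
\PP_\eta\big(|\tau_x-g_\eta(x)|>\eps g_\eta(x)+r\big)\le C_2e^{-c_2(g_\eta(x)+r)}.
\]
\end{theorem}

The set of Theorem \ref{thm_main} is $K=\{u\in\R_+^d:g(u)\le1\}$. The next statement contains the two conjectures of \cite[Section 2]{CoM}.

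\begin{corollary}\label{cor_shape}
In the dynamics on $\N^d$ with minimal boundary condition started from $\one$, let $\theta^0_x$ be the first time $x$ is at zero and $S_t=\{u\in\R_+^d:\theta^0_{\lfloor u\rfloor}\le t\}$. Then $\E(\theta^0_{\lfloor nu\rfloor})/n\to g(u)$ for any $u\in\R_+^d$. Moreover, almost surely, for any $\eps\in\,]0,1[$ and all large enough $t$,
\[
(1-\eps)tK\subset S_t\subset(1+\eps)tK.
\]
The same holds with $\theta_x$ in place of $\theta_x^0$.
\end{corollary}

Finally, consider the dynamics in $\Lambda_L=\{0,\dots,L\}^d$. It is ergodic when the boundary condition makes the origin free. We set $d_L(t)=\max_\eta\Delta_t(\eta,\Lambda_L)$.

\begin{corollary}\label{cor_cutoff}
(i) Take any sequence of ergodic boundary conditions and let $T_L=\max_{x\in\Lambda_L}g_\one(x)$. For any $\eps\in\,]0,1[$, $d_L((1-\eps)T_L)\to1$ and $d_L((1+\eps)T_L)\to0$.

(ii) There is $\sigma=\sigma(p)>0$ such that, for the minimal boundary condition and any $s\in\R$,
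\[
d_L\big(L/v+s\sigma\sqrt L\big)\longrightarrow1-\Phi(s)^d,
\]
where $\Phi$ is the standard normal distribution function.
\end{corollary}

\section{Proof of Theorems \ref{thm_main}, \ref{thm_rate} and \ref{thm_times}}\label{sec_thm}

We first establish the monotonicity of first update times (Section \ref{sub_dual}). We then show that a zero is at least as effective as a one-dimensional East model at equilibrium, which gives Theorem \ref{thm_rate} (Section \ref{sub_1d}). These two facts make $\theta_x$ subadditive in law (Section \ref{sub_restart}). We prove that $\theta_x$ is concentrated (Section \ref{sub_conc}), derive exponential estimates (Section \ref{sub_exp}), compare the diagonals with the axes (Section \ref{sub_diag}), and conclude in Section \ref{sub_end}.

We denote by $Z_x$ the set of times at which $x$ is at zero, and by $C_x$ the set of times at which it is free. The $\sigma$-algebra $\cF_D$ is generated by the clocks and coins of the sites of $D$, and $\preceq$ is stochastic domination. In an infinite domain, the evolution of finitely many spins in a bounded time interval coincides, with probability tending to 1, with the one obtained by freezing the spins outside a large box at their initial values. We use this to reduce some statements to finite domains.

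\subsection{Comparing boundary conditions with a dual process}\label{sub_dual}

We need time-dependent boundary conditions. Let $U\subset\Z^d$ be finite and let $B=(B_z)_{z\in U}$ be subsets of $\R_+$, each of them locally a finite union of intervals. In the \emph{dynamics in $U$ with sources $B$}, of law $\PP^B_\eta$, a site $z$ is free at time $s$ if $s\in B_z$ or if a lower neighbour of $z$ in $U$ is at zero. A boundary condition corresponds to $B_z\in\{\emptyset,\R_+\}$.

Such dynamics arise by conditioning. Suppose that $U$ is a finite subset of the domain that contains every site of the domain lying between two sites of $U$. Let $D$ be the set of the other sites of the domain that lie below a site of $U$. Then $D$ evolves autonomously. Given $\cF_D$, the evolution in $U$ is a dynamics with sources, where one adds to $B_z$ the times at which a lower neighbour of $z$ outside $U$ is at zero. We call this \emph{conditioning below $U$}.

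Let $\xi_x(\eta)=(\eta(x)-p)/q$ and $\xi_A=\prod_{x\in A}\xi_x$. The time $\tau_x$ depends neither on $\eta(x)$ nor on the coins of $x$. Hence, as in \cite[Section 4]{Mareche},
\begin{equation}\label{eq_xi}
\E_\eta(\xi_x(\eta_t))=\xi_x(\eta)\,\PP_\eta(\tau_x>t).
\end{equation}

The \emph{dual process} $(A_s)_{s\ge0}$ takes values in the subsets of $U$ and has its own clocks $\widehat\Pi_z$, of rate 1. A ring at $z$ is \emph{effective} if $z\in A_s$. At an effective ring at $z$, each lower neighbour of $z$ in $U$ is \emph{resampled}: independently of everything else, it is declared to be in $A_s$ with probability $q$ and out of $A_s$ otherwise. Let $R_z$ be the set of effective rings at $z$ and $\zeta_z=\inf R_z$. We write $\hP_x$ for the law of the dual started from $\{x\}$. It does not depend on $B$.

\begin{lemma}\label{lem_dual}
For any $x\in U$ and $t\ge0$, $\ \PP^B_\one(\tau_x>t)=\hP_x\big(\forall z\in U,\ (t-R_z)\cap B_z=\emptyset\big)$.
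\end{lemma}

\begin{proof}
Consider a time interval on which $S=\{z:s\in B_z\}$ is constant. Let $\mathcal L_S$ be the generator and $c_z$ the indicator that $z$ is free. Since $\xi_z$ is centred, $\mathcal L_S\xi_A=-\sum_{z\in A}c_z\xi_A$. If $z\in S$, then $c_z=1$. Otherwise $1-c_z=\prod_{y\in N}\eta(y)$, where $N$ is the set of lower neighbours of $z$ in $U$. Since $\eta(y)\xi_y=\eta(y)=p+q\xi_y$, we have
\[
(1-c_z)\,\xi_A=\xi_{A\setminus N}\prod_{y\in N}(p+q\xi_y).
\]
This is the mean of $\xi_{A'}$, where $A'$ is obtained from $A$ by resampling $N$. So $\mathcal L_S$, acting on the variable $\eta$ of $\xi_A(\eta)$, has the same effect as the generator of the dual killed at the effective rings in $S$, acting on the variable $A$. The same then holds for the semigroups.

Composing them over the successive intervals, we find that $\E^B_\eta(\xi_x(\eta_t))$ is the expectation under $\hP_x$ of $\xi_{A_t}(\eta)$, restricted to the event that no $s\in R_z$ satisfies $t-s\in B_z$. We conclude by \eqref{eq_xi}, since $\xi_A(\one)=1$.
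\end{proof}

If $[z,x]\subset U$, the restriction of the dual to $[z,x]$ is autonomous under $\hP_x$. Applying the lemma to this box with $z$ as the only source, we get
\begin{equation}\label{eq_zeta}
\zeta_z\text{ under }\hP_x\text{ has the law of }\theta_{x-z}.
\end{equation}

Lemma \ref{lem_dual} shows that $\PP^B_\one(\tau_x>t)$ is non-increasing in $B$. For other initial configurations we remove the zeros one at a time, from the top.

\begin{lemma}\label{lem_mono}
Let $B'_z=\R_+$ if a lower neighbour of $z$ in $U$ is at zero in $\eta$, and $B'_z=B_z$ otherwise. Then
\[
\PP_\one^{B'}(\tau_x>t)\le\PP^B_\eta(\tau_x>t)\le\PP^B_\one(\tau_x>t).
\]
\end{lemma}

\begin{proof}
Let $y$ be a maximal zero of $\eta$ and let $\eta'$ be $\eta$ with this zero removed. Let $B''$ be obtained from $B$ by setting $B_z''=\R_+$ at the upper neighbours of $y$. By induction on the number of zeros, it is enough to prove
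\[
\PP^{B''}_{\eta'}(\tau_x>t)\le\PP^B_\eta(\tau_x>t)\le\PP^B_{\eta'}(\tau_x>t).
\]
The three terms are equal unless $x\in U'=\{z\in U:z>y\}$. Run the three dynamics with the same clocks and coins. Outside $U'$ they differ only at $y$, where $Z_y$ is larger from $\eta$ than from $\eta'$. In $U'$ they all start from $\one$. After conditioning below $U'$, their sources are therefore ordered, the largest on the left. Lemma \ref{lem_dual} gives the claim.
\end{proof}

In a box, Lemmas \ref{lem_dual} and \ref{lem_mono} bound $\PP_\eta(\tau_x\le t)$ by the probability that $\zeta_z\le t$ for some $z$ that is free in $\eta$. By \eqref{eq_zeta} and approximation, in any domain,
\begin{equation}\label{eq_union}
\PP_\eta(\tau_x\le t)\le\sum_{z\le x,\ z\text{ free in }\eta}\PP(\theta_{x-z}\le t).
\end{equation}

\subsection{Comparing with the one-dimensional model at equilibrium}\label{sub_1d}

Let $Z$ be the set of times at which the origin is at zero in the stationary East model on $\Z$, and let $\Pi$ be an independent Poisson process of rate 1. For $J\subset\R_+$ finite and $I\subset\R_+$ a finite union of bounded intervals, set
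\[
\varphi(J)=\PP(Z\cap J=\emptyset),\qquad\psi(I)=\E\big(\varphi(\Pi\cap I)\big).
\]
The function $\varphi$ is non-increasing. By stationarity and reversibility, it is invariant under translations and reflections of $J$. The quantity $\psi(I)$ is the probability that a given site of the stationary model is not updated during $I$. Multiplying \eqref{eq_xi} by $\xi_x(\eta)$ and integrating against $\mu$ gives $\mu(\xi_x^2)\psi([0,t])=\E_\mu(\xi_x(\eta_0)\xi_x(\eta_t))\le e^{-\gamma t}\mu(\xi_x^2)$ (compare \cite[Appendix]{CFM16}). Thus
\begin{equation}\label{eq_psi}
\psi(I)\le e^{-\gamma\Leb(I)}\quad\text{for any interval }I.
\end{equation}

\begin{lemma}\label{lem_void}
(i) Consider any domain and boundary condition. If $z$ is free in $\eta$, $x\ge z$ and $n=|x-z|$, then
\begin{gather*}
\PP_\eta(C_x\cap J=\emptyset)\le p^{-n}\varphi(J),\qquad \PP_\eta(Z_x\cap J=\emptyset)\le p^{-n-1}\varphi(J),\\
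\PP_\eta(x\text{ is not updated during }I)\le p^{-n}\psi(I).
\end{gather*}
(ii) For the dual process started from any set containing $z$, $\hP(\forall s\in J,\ z\notin A_s)\le\varphi(J)$.
\end{lemma}

\begin{proof}
We may assume that the domain is finite and that $J=\{s_1<\dots<s_m\}$ is not empty. Let $I_j=\,]s_{j-1},s_j]$, and let $\cI$ be the union of a random subfamily of $I_2,\dots,I_m$, where each interval is kept independently with probability $q$. The set $\Theta_y=\Pi_y\cap C_y$ of update times of a site $y$ is independent of its coins. Writing $\ind$ for indicators, we therefore have
\begin{equation}\label{eq_onesite}
\PP(Z_y\cap J=\emptyset\,|\,\Theta_y)=\PP(s_1\notin Z_y\,|\,\Theta_y)\prod_{j=2}^m\big(p+q\,\ind_{\{\Theta_y\cap I_j=\emptyset\}}\big).
\end{equation}
The product equals $\PP(\Theta_y\cap\cI=\emptyset\,|\,\Theta_y)$. In the stationary model on $\Z$ the first factor is $p$, so
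\begin{equation}\label{eq_fixed}
\varphi(J)=p\,\E(\psi(\cI)).
\end{equation}

We claim that $\PP_\eta(Z_y\cap J=\emptyset)\le\varphi(J)$ for all $J$ and all $\eta$ with $\eta(y)=0$. This is obvious for a frozen zero. Let $y$ be in the domain and assume the claim for its lower neighbours. The first factor in \eqref{eq_onesite} is now $p\,\ind_{\{\tau_y\le s_1\}}$. At time $\tau_y$ some lower neighbour $y'$ is at zero. Moreover $\Theta_y\supset\Pi_y\cap Z_{y'}$, and the evolution of $y'$ does not use $\Pi_y$. We apply the strong Markov property at $\tau_y$, then the claim for $y'$ to the finite set $\Pi_y\cap\cI$, translated by $-\tau_y$. On $\{\tau_y\le s_1\}$, this bounds the conditional probability of $\{\Theta_y\cap\cI=\emptyset\}$ by $\E(\psi(\cI))$. By \eqref{eq_fixed} the claim holds for $y$, hence for all sites by induction.

The claim gives the first inequality of (i) for $x=z$. If the first inequality holds at $x$, we get the third by taking $J=\Pi_x\cap I$. We then get the second from \eqref{eq_onesite} and \eqref{eq_fixed}, bounding the first factor by 1. Since $C_{x+e_i}\supset Z_x$, this gives the first inequality at $x+e_i$. So (i) follows by induction on $n$.

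For (ii), we repeat the proof of the claim with $\widehat Z_y=\{s:y\in A_s\}$ in place of $Z_y$ and with upper neighbours in place of lower ones. The set $\Theta_y$ of resampling times of $y$ is the union of the $R_{y'}=\widehat\Pi_{y'}\cap\widehat Z_{y'}$ over the upper neighbours $y'$ of $y$. It is independent of the outcomes of these resamplings, so \eqref{eq_onesite} holds. At the first resampling of $y$, the upper neighbour $y'$ that rings belongs to $A_s$, and its evolution does not use $\widehat\Pi_{y'}$. The induction therefore goes through. It starts from the sites with no upper neighbour in $U$, which are never resampled.
\end{proof}

To pass from update times to total variation, we condition as in \cite[Proposition 3.1]{CFM15}.

\begin{lemma}\label{lem_TV}
For any finite $V\subset\Lambda$ and $t,r\ge0$,
\[
\Delta_t(\eta,V)\le\sum_{x\in V}\PP_\eta(\tau_x>t),\qquad
\Delta_{t+r}(\eta,V)\le\PP_\eta\Big(\max_{x\in V}\tau_x>t\Big)+|V|e^{-\gamma r}.
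\]
\end{lemma}

\begin{proof}
Let $x$ be maximal in $V$. The time $\tau_x$ and the spins in $V\setminus\{x\}$ are determined by the clocks and by the coins of the sites other than $x$. Given these, $\eta_t(x)$ has law Bernoulli$(p)$ on $\{\tau_x\le t\}$. Hence $\Delta_t(\eta,V)\le\Delta_t(\eta,V\setminus\{x\})+\PP_\eta(\tau_x>t)$, and the first bound follows by induction.

Now apply the first bound to the dynamics restarted at time $t$, on the event $\{\max_V\tau_x\le t\}$. This gives
\[
\Delta_{t+r}(\eta,V)\le\PP_\eta\Big(\max_{x\in V}\tau_x>t\Big)+\sum_{x\in V}\PP_\eta\big(\tau_x\le t,\ x\text{ is not updated during }]t,t+r]\big).
\]
The site $x$ is free at time $\tau_x$. By the strong Markov property, Lemma \ref{lem_void} and \eqref{eq_psi}, each term of the sum is at most $e^{-\gamma r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rate}]
If $x>y$, some $z=y+e_i$ satisfies $z\le x$, and $z$ is free. The two inequalities follow from Lemma \ref{lem_TV}, Lemma \ref{lem_void} and \eqref{eq_psi}.

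Suppose that $\Delta_t(\eta^*,\{ne_1\})=O(e^{-\gamma't})$ for every $n\ge1$. By \eqref{eq_xi}, $\PP_{\eta^*}(\tau_{ne_1}>t)=O(e^{-\gamma't})$. Under $\PP_{\eta^*}$, the sites $e_1,\dots,ne_1$ follow the East dynamics on $\{1,\dots,n\}$ with a frozen zero at 0, started from $\one$. By Lemmas \ref{lem_mono} and \ref{lem_TV}, this chain is at distance $O(e^{-\gamma't})$ from equilibrium for any initial configuration, so its spectral gap is at least $\gamma'$. Any local function on $\{0,1\}^\Z$ has a translate supported in some $\{2,\dots,n\}$. Its Dirichlet forms for the finite chain and for the dynamics on $\Z$ are then equal. Hence $\gamma\ge\gamma'$.
\end{proof}

\subsection{Restarting the dynamics from a free site}\label{sub_restart}

Let $\kappa=q^2\gamma/3$, and let $\cE$ denote an exponential variable of rate $\kappa$, independent of everything else.

\begin{lemma}\label{lem_overlap}
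If $[z,x]\subset U$ and $r\ge0$, then $\hE_x\big(\varphi(R_z\cap[0,\zeta_z+r])\,\big|\,\zeta_z\big)\le e^{-\kappa r}$.
\end{lemma}

\begin{proof}
By \eqref{eq_zeta} and Lemma \ref{lem_void}, $\zeta_z$ is finite. By the strong Markov property at $\zeta_z$, it suffices to bound $\hE(\varphi(R_z\cap[0,r]))$ for a dual with $z\in A_0$. This is the probability that $Z\cap\widehat\Pi_z\cap\widehat Z_z\cap[0,r]$ is empty, where the three random sets are independent. We apply Lemma \ref{lem_void}(ii) with $J=Z\cap\widehat\Pi_z\cap[0,r]$ and get the bound $\E(e^{-\Leb(Z\cap Z'\cap[0,r])})$, where $Z'$ is an independent copy of $Z$.

Two independent East models on $\Z$ form a reversible process with spectral gap $\gamma\le1$. Let $\mathcal D$ be its Dirichlet form and $G$ the event that both origins are at zero, which has probability $q^2$. If $f$ has mean $\bar f$, then $q|\bar f|\le\|f\ind_G\|_2+\|f-\bar f\|_2$. Therefore
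\[
\|f\|_2^2=\bar f^2+\Var(f)\le3q^{-2}\big(\|f\ind_G\|_2^2+\Var(f)\big)\le\kappa^{-1}\big(\|f\ind_G\|_2^2+\mathcal D(f)\big).
\]
The Feynman--Kac formula then gives $\E(e^{-\Leb(Z\cap Z'\cap[0,r])})\le e^{-\kappa r}$.
\end{proof}

\begin{proposition}\label{prop_restart}
For any domain and boundary condition, if $z$ is free in $\eta$ and $x\ge z$, then under $\PP_\eta$ we have $\tau_x\preceq\theta_{x-z}+\cE$.
\end{proposition}

\begin{proof}
Condition below $U=[z,x]$, so that $B_z=C_z$. By Lemma \ref{lem_mono} and Lemma \ref{lem_dual}, in which we keep only the condition at $z$,
\[
\PP_\eta(\tau_x>t)\le\E_\eta\Big(\hP_x\big((t-R_z)\cap C_z=\emptyset\big)\Big).
\]
We integrate first over $C_z$, using Lemma \ref{lem_void}(i) and the invariance of $\varphi$. By Lemma \ref{lem_overlap} and \eqref{eq_zeta},
\[
\PP_\eta(\tau_x>t)\le\hE_x\big(\varphi(R_z\cap[0,t])\big)\le\hE_x\big(e^{-\kappa(t-\zeta_z)_+}\big)=\PP(\theta_{x-z}+\cE>t).\qedhere
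\]
\end{proof}

The site $x$ is free at time $\theta_x$. With $\theta'$ an independent copy of $\theta$, the strong Markov property yields
\begin{equation}\label{eq_sub}
\theta_{x+y}\preceq\theta_x+\theta'_y+\cE\qquad(x,y\in\N^d).
\end{equation}
By Lemma \ref{lem_void}, $\PP(\theta_x>t)\le p^{-|x|}e^{-\gamma t}$. So $h(x)=\E(\theta_x)+1/\kappa$ is finite and subadditive, and we can define
\[
g(x)=\lim_{n\to\infty}\frac{h(nx)}n=\inf_{n\ge1}\frac{h(nx)}n\le h(x).
\]
The function $g$ is symmetric, subadditive and homogeneous, and $g(x)\le|x|g(e_1)$. We extend it to $\mathbb Q_+^d$ by homogeneity. Note that if $x$ lies in the span of $e_1,\dots,e_k$, then $\theta_x$ has the same law as in dimension $k$.

In the other direction we have an inequality in the style of Simon \cite{Simon}.

\begin{lemma}\label{lem_cut}
Let $D\subset[0,x]$ contain $0$ but not $x$, and suppose that $[0,y]\subset D$ whenever $y\in D$. Then
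\[
\PP(\theta_x\le t)\le\sum_{(y,z)}\PP(\theta_y+\theta'_{x-z}\le t),
\]
where the sum runs over $y\in D$ and the upper neighbours $z\in[0,x]\setminus D$ of $y$. Consequently, for any $\lambda>0$, the function $Q(x)=\E(e^{-\lambda\theta_x})$ satisfies $Q(x)\le\sum_{(y,z)}Q(y)Q(x-z)$.
\end{lemma}

\begin{proof}
Condition below $U=[0,x]\setminus D$. The set $B_z$ is contained in the union of the $[\theta_y,\infty[$ over the lower neighbours $y\in D$ of $z$. So $(t-R_z)\cap B_z\neq\emptyset$ implies $\theta_y+\zeta_z\le t$ for one of them. The first claim follows from Lemma \ref{lem_dual} and \eqref{eq_zeta}. For the second, integrate against $\lambda e^{-\lambda t}\mathrm dt$.
\end{proof}

With $D=\{0\}$ and $\lambda=2d-1$ we have $Q(0)=1/(2d)$, so $Q(x)\le2^{-|x|}$ by induction. Jensen's inequality then gives $g(x)\ge c|x|$. On an axis the sum in Lemma \ref{lem_cut} has a single term, so $n\mapsto\E(\theta_{(n-1)e_1})$ is superadditive. Together with $g\le h$, this gives
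\begin{equation}\label{eq_axis}
ng(e_1)-1/\kappa\le\E(\theta_{ne_1})\le(n+1)g(e_1).
\end{equation}

\subsection{Proving that $\theta_x$ is concentrated}\label{sub_conc}

We use a martingale, as Kesten \cite{Kesten} did in first-passage percolation and Lin and Smith \cite{LS} for the North-East model. Ours reveals the diagonal hyperplanes one after the other.

\begin{proposition}\label{prop_conc}
For any $n\ge2$, $m\ge2$ and $x\in\N^d$ with $|x|\le n$,
\[
\|\theta_x-\E(\theta_x)\|_m\le Cm\big(m+(d-1)\log n\big)\sqrt n.
\]
\end{proposition}

\begin{proof}
Let $H_k=\{z\in[0,x]:|z|=k\}$, so that $|H_k|\le(n+1)^{d-1}$. Let $\cG_k=\cF_{H_0\cup\dots\cup H_k}$, with $\cG_{-1}$ trivial, and $M_k=\E(\theta_x|\cG_k)$. Then $M_{|x|}=\theta_x$. Burkholder's inequality \cite{Burkholder} bounds the $L^m$ norm of a centred martingale by $m-1$ times that of its square function. With Minkowski's inequality, it gives
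\[
\|\theta_x-\E(\theta_x)\|_m\le(m-1)\Big(\sum_{k=0}^{|x|}\|M_k-M_{k-1}\|_m^2\Big)^{1/2}.
\]
For any $\cG_{k-1}$-measurable $Y_k$ we have $\|M_k-M_{k-1}\|_m\le2\|M_k-Y_k\|_m$. So it is enough to find such a $Y_k$ with $\|M_k-Y_k\|_m\le C(m+(d-1)\log n)$.

For $k=|x|$, let $Y_k$ be the first time $x$ is free. Then $\PP(M_k-Y_k>r)\le e^{-\gamma r}$ by Lemma \ref{lem_void}.

Now let $k<|x|$. Conditioning below $U=\bigcup_{j>k}H_j$ and using Lemma \ref{lem_dual}, we get
\begin{equation}\label{eq_Mk}
M_k=\hE_x\Big(\Leb\big\{t\ge0:\forall z\in H_{k+1},\ (t-R_z)\cap C_z=\emptyset\big\}\Big).
\end{equation}
For $z\in H_{k+1}$, let $a_z$ be the first time at which some lower neighbour of $z$ in $H_k$ is free. This is a $\cG_{k-1}$-measurable stopping time, and $C_z\subset[a_z,\infty[$. Define
\[
Y=\min_{z\in H_{k+1}}(a_z+\zeta_z),\qquad W_z=\Leb\big\{r\ge0:(a_z+\zeta_z+r-R_z)\cap C_z=\emptyset\big\}.
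\]
The set in \eqref{eq_Mk} contains $[0,Y[$, and its measure is at most $Y+\max_zW_z$. So $Y_k=\hE_x(Y)$ is $\cG_{k-1}$-measurable and $0\le M_k-Y_k\le\hE_x(\max_zW_z)$.

Fix $z$, $r$ and the dual. By the strong Markov property at $a_z$ and Lemma \ref{lem_void}(i), applied to $z$ and its free lower neighbour, $r$ belongs to the set defining $W_z$ with probability at most $p^{-1}\varphi(R_z\cap[0,\zeta_z+r])$. By Lemma \ref{lem_overlap}, the average of this bound over the dual is at most $p^{-1}e^{-\kappa r}$. Since $r\mapsto e^{\kappa r/2}$ is increasing, we deduce
\[
\E\,\hE_x\big(e^{\kappa W_z/2}\big)\le1+\int_0^\infty\frac\kappa2e^{\kappa r/2}p^{-1}e^{-\kappa r}\,\mathrm dr=1+p^{-1}.
\]
A union bound gives $\|\max_zW_z\|_m\le C(m+\log|H_{k+1}|)$, and Jensen's inequality ends the proof.
\end{proof}

We can now identify $g(e_1)$.

\begin{lemma}\label{lem_CLT}
We have $g(e_1)=1/v$, and $(\theta_{ne_1}-n/v)/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2)$ for some $\sigma=\sigma(p)>0$.
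\end{lemma}

\begin{proof}
We may take $d=1$. Under $\PP_{\eta^*}$, $\tau_n$ has the law of $\theta_{n-1}$ and increases with $n$. Let $k=\lfloor n^{1/4}\rfloor$. The second bound of Lemma \ref{lem_TV} for $V=\{n-k,\dots,n\}$ gives the right-hand inequality in
\[
\PP_{\eta^*}(X_t\ge n)\le\PP_{\eta^*}(\tau_n\le t)\le\PP_{\eta^*}(X_{t+k}\ge n-k)+p^k+(k+1)e^{-\gamma k},
\]
and the left-hand one is obvious. So \eqref{eq_GLM} implies the convergence in law, with $\sigma^2=\sigma_*^2/v^3$. By Proposition \ref{prop_conc} with $m=4$ and \eqref{eq_axis}, we get $g(e_1)=1/v$ and $\Var(\theta_n)/n\to\sigma^2$.

It remains to see that $\sigma>0$. For $0\le k<n$, formula \eqref{eq_Mk} reads $M_k=\hE_n(\Leb\{t\geq0:(t-R_{k+1})\cap Z_k=\emptyset\})$. Let $s<s'$ be the first two update times of $k$. If the coin used at time $s$ is changed from 1 to 0, then $Z_k$ increases by $[s,s'[$, and the set of times $t$ in the formula loses at least $\zeta_{k+1}+[s,s'[$. So $M_k$ decreases by at least $s'-s$, which dominates an exponential variable of mean 1. Hence $\E((M_k-M_{k-1})^2)\ge2pq$ and $\Var(\theta_n)\ge2pqn$.
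\end{proof}

\subsection{Obtaining exponential estimates}\label{sub_exp}

\begin{proposition}\label{prop_exp}
The function $g$ has a continuous extension to $\R_+^d$. For any $\eps>0$ there are $\lambda,\lambda'>0$ and $C_3\ge1$ such that $\lambda'<\kappa$ and, for any $x\in\N^d$,
\begin{align}
\E(e^{-\lambda\theta_x})&\le C_3e^{-\lambda(g(x)-\eps|x|)},\label{eq_low}\\
\E(e^{\lambda'\theta_x})&\le C_3e^{\lambda'(g(x)+\eps|x|)}.\label{eq_up}
\end{align}
\end{proposition}

\begin{proof}
\emph{Proof of \eqref{eq_low}.} We propagate an estimate obtained at one large scale, in the spirit of \cite{GK}. Let $\ell$ be a large integer, $\lambda=\ell^{-4/5}$ and $Q(x)=\E(e^{-\lambda\theta_x})$. Let $|y|=\ell$. We apply Markov's inequality and Proposition \ref{prop_conc} with $m=c\ell^{1/4}$, for $c=c(\eps)$ small. Since $\E(\theta_y)\ge g(y)-1/\kappa$, this gives $\PP(\theta_y\le g(y)-\eps\ell/2)\le e^{-c\ell^{1/4}}$. As $\lambda g(y)\le\ell^{1/5}/v$, for $\ell$ large enough we get
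\[
Q(y)\le2e^{-\lambda(g(y)-\eps\ell/2)}\qquad\text{and}\qquad2d(\ell+1)^de^{\lambda/v-\lambda\eps\ell/2}\le1.
\]
Fix such an $\ell$. Inequality \eqref{eq_low} holds for $|x|\le\ell$ if $C_3\ge e^{\lambda\ell/v}$. For $|x|>\ell$ we use induction on $|x|$ and Lemma \ref{lem_cut} with $D=\{y\in[0,x]:|y|\le\ell\}$. There are at most $d(\ell+1)^d$ pairs $(y,z)$. Each of them satisfies $|y|=\ell$, $|x-z|\le|x|-\ell$ and $g(y)+g(x-z)\ge g(x)-1/v$. Thus
\[
Q(x)\le2d(\ell+1)^d\,C_3\,e^{-\lambda(g(x)-1/v-\eps|x|+\eps\ell/2)}\le C_3e^{-\lambda(g(x)-\eps|x|)}.
\]

\emph{Continuity.} The difficulty is at the boundary of the orthant, as in directed percolation \cite{Martin}. Let $x\in\N^d$ with $x_d=0$ and let $m\ge1$. Applying Lemma \ref{lem_cut} $m$ times with $D$ the bottom face $\{y_d=0\}$ of the box, and then \eqref{eq_low}, we get
\[
Q(x+me_d)\le\sum_{y^{(0)}+\dots+y^{(m)}=x}\ \prod_{j=0}^mQ(y^{(j)})\le\binom{|x|+m}{m}^dC_3^{m+1}e^{-\lambda(g(x)-\eps|x|)}.
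\]
Take $x=nu$ and $m=ns$, with $u\in\mathbb Q_+^d$, $u_d=0$, $|u|\le1$ and $s\in\,]0,1]$ rational. Jensen's inequality gives, as $n\to\infty$,
\[
g(u+se_d)-g(u)\ge-\eps-\frac s\lambda\Big(\log C_3+d\log\frac{2e}s\Big).
\]
Since $g$ is convex on $\mathbb Q_+^d$, the left-hand side is non-decreasing in $u_d$, so the bound also holds when $u_d>0$. Moreover $g(u+se_d)-g(u)\le s/v$. As $\eps$ is arbitrary and $g$ is symmetric, $g$ is uniformly continuous on $\{u\in\mathbb Q_+^d:|u|\le1\}$. By homogeneity it extends continuously to $\R_+^d$.

\emph{Proof of \eqref{eq_up}.} Choose $\ell\ge d/\eps$ such that $|g(u)-g(u')|\le\eps$ whenever $|u|,|u'|\le1$ and $|u-u'|\le d/\ell$. Choose $j\geq1$ such that $h(jy)+1\le j(g(y)+\eps\ell)$ for all $y\in\N^d$ with $|y|\le\ell$. Finally choose $\lambda'\in\,]0,\kappa[$ so small that $\E(e^{\lambda'(\theta_z+\cE)})\le e^{\lambda'(h(z)+1)}$ for all $|z|\le j\ell$.

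Let $n=|x|\ge1$, $y=\lfloor\ell x/n\rfloor$ and $k=\lfloor n/(j\ell)\rfloor$. Then $g(y)\le\ell(g(x)/n+\eps)$, and $x$ is the sum of $k$ copies of $jy$ and of at most $j\ell+\eps n$ basis vectors. Iterating \eqref{eq_sub}, we get
\[
\frac1{\lambda'}\log\E(e^{\lambda'\theta_x})\le kj(g(y)+\eps\ell)+(j\ell+\eps n)(h(e_1)+1)\le g(x)+2\eps n+(j\ell+\eps n)(h(e_1)+1).
\]
This is \eqref{eq_up} with $\eps$ multiplied by a constant.
\end{proof}

\subsection{Proving that the diagonals are reached faster than the axes}\label{sub_diag}

\begin{proposition}\label{prop_diag}
For $2\le k\le d$, $g(e_1+\dots+e_k)<1/v$.
\end{proposition}

\begin{proof}
By restriction to a face we may take $k=d\ge2$. The idea is that a zero frees $d$ sites of the next hyperplane, so the hyperplanes should progress faster than a one-dimensional model run at speed $d$. We work under $\PP_{\eta^*}$. Let $Z^i$ be the set of times at which some $x\in\N^d$ with $|x|=i$ is at zero, so that $Z^0=\R_+$. Let $\cG_i=\cF_{\{x\in\N^d:|x|\le i\}}$.

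Consider the dynamics on $\{1,\dots,n\}\subset\Z$ with clocks of rate $d$, started from $\one$, whose only source is a set $B$ at site 1. Let $\Psi_n(B)$ be the mean of $\tau_n$ for this dynamics. By Lemma \ref{lem_dual} and a time change,
\[
\Psi_n(B)=\hE\big(\Leb\{t\ge0:(t-R)\cap B=\emptyset\}\big),
\]
where $R$ is the set of effective rings at site 1 of the dual of rate $d$ started from $\{n\}$. Conditioning on the first site shows that $\Psi_{n+1}(Z^i)=\E(\Psi_n(\widetilde Z)|\cG_i)$. Here $\widetilde Z$ is the set of times at zero of an auxiliary spin, which starts at 1 and is updated at rate $d$ during $Z^i$. We claim that for all $i\ge0$ and $n\ge1$,
\begin{equation}\label{eq_gain}
\E(\Psi_n(Z^{i+1}))+c_0\le\E(\Psi_{n+1}(Z^i)),\qquad\text{where }c_0=pq(1-e^{-1})^2e^{-1-2d}.
\end{equation}

Let $J=\{s_1<\dots<s_m\}\subset\R_+$, $s_0=0$ and $I_j=\,]s_{j-1},s_j]$. Given $\cG_i$, the sites $z\in\N^d$ with $|z|=i+1$ evolve independently. Therefore
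\begin{align*}
\PP(Z^{i+1}\cap J=\emptyset\,|\,\cG_i)&=\prod_{j=1}^m\ \prod_{|z|=i+1}\big(p+qe^{-\Leb(C_z\cap I_j)}\big),\\
\PP(\widetilde Z\cap J=\emptyset\,|\,\cG_i)&=\prod_{j=1}^m\big(p+qe^{-d\Leb(Z^i\cap I_j)}\big).
\end{align*}
We have $\sum_z\Leb(C_z\cap I_j)\ge d\Leb(Z^i\cap I_j)$. We also have the identity
\begin{equation}\label{eq_id}
(p+q\alpha)(p+q\beta)=p+q\alpha\beta-pq(1-\alpha)(1-\beta).
\end{equation}
Applying it repeatedly with $\alpha,\beta\in[0,1]$ shows that the first probability is at most the second, for every $J$.

To obtain a gain, let $a=\min Z^i$ and $\zeta=\min R$. With probability at least $e^{-1}$, the site that is at zero at time $a$ in the $i$-th hyperplane remains so until $a+1$. Independently, with probability at least $e^{-2d}$, $R$ does not meet $]\zeta,\zeta+2]$. Suppose that both events occur, and let $t\in a+\zeta+[1,2]$ and $J=(t-R)\cap\R_+$. Then $s_m=t-\zeta\ge a+1$ and the other points of $J$ are smaller than $a$. So all factors with $j<m$ are equal to 1, and at least two sites $z$ satisfy $\Leb(C_z\cap I_m)\ge1$. We group all the sites but one of these two, and apply \eqref{eq_id} to this site and the group. The two probabilities then differ by at least $pq(1-e^{-1})^2$. Integrating over $t$, $R$ and $\cG_i$ proves \eqref{eq_gain}.

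We have $\Psi_{n+1}(Z^0)=\E(\theta_{ne_1})/d$ and $\Psi_1(Z^n)\ge\min Z^n\ge\min_{|x|=n}\tau_x$, the minimum being over $\N^d$. So $n$ applications of \eqref{eq_gain} and \eqref{eq_axis} give
\[
\E_{\eta^*}\Big(\min_{|x|=n}\tau_x\Big)\le\frac{n+1}{dv}-c_0n.
\]
On the other hand, by symmetry and convexity, $g(y)\ge|y|\,g(e_1+\dots+e_d)/d$. By \eqref{eq_union}, \eqref{eq_low} and a union bound over the polynomially many sites $x$, the left-hand side is at least $n\,g(e_1+\dots+e_d)/d-o(n)$. Hence $g(e_1+\dots+e_d)\le1/v-dc_0$.
\end{proof}

Let $x\in\N^d$ with $x_1\ge\dots\ge x_d$, and set $x_{d+1}=0$. Then $x=\sum_k(x_k-x_{k+1})(e_1+\dots+e_k)$. By the subadditivity of $h$, \eqref{eq_axis} and Proposition \ref{prop_diag}, there is $\delta>0$ such that
\begin{equation}\label{eq_mean}
\E(\theta_x)\le x_1/v-\delta x_2+C.
\end{equation}
In particular $g(u)\le\max_iu_i/v$.

\subsection{Ending the proofs of Theorems \ref{thm_main} and \ref{thm_times}}\label{sub_end}

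\begin{proof}[Proof of Theorem \ref{thm_times}]
The properties of $g$ have all been established. Since $g(x)\ge c|x|$, the term $\eps|x|$ in Proposition \ref{prop_exp} can be replaced by $\eps g(x)/2$. We may assume $\eps<1$. Write $G=g_\eta(x)$. The infimum is attained at some free site $z$. By Proposition \ref{prop_restart} and \eqref{eq_up},
\[
\PP_\eta(\tau_x>(1+\eps)G+r)\le\E(e^{\lambda'\cE})\,C_3\,e^{-\lambda'(\eps G/2+r)}.
\]
By \eqref{eq_union} and \eqref{eq_low},
\begin{align*}
\PP_\eta(\tau_x\le(1-\eps)G-r)&\le C_3\,e^{\lambda((1-\eps)G-r)}\sum_{y\in\N^d,\ g(y)\ge G}e^{-\lambda(1-\eps/2)g(y)}\\
&\le C_3\,e^{-\lambda(\eps G/4+r)}\sum_{y\in\N^d}e^{-\lambda\eps g(y)/4},
\end{align*}
and the last sum is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $K=\{g\le1\}$. The properties of $g$ show that $K$ is compact and convex, and give (iii). For (i) and (ii) we may assume that $t$ is large.

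By continuity and homogeneity, there is $\alpha>0$ such that $g(u')\le(1-\eps/2)t$ whenever $g(u)\le(1-\eps)t$ and $|u-u'|\le2d\alpha t$. Let $V=((1-\eps)tK\cap\Z^d)\setminus\{0\}$, and suppose that $\eta$ has a zero $y\in\{-\lfloor\alpha t\rfloor,\dots,0\}^d$. For any $x\in V$, some $z=y+e_i$ satisfies $z\le x$. This site is free and $|z|\le2d\alpha t$, so $g_\eta(x)\le(1-\eps/2)t$. Theorem \ref{thm_times}, with $\eps/4$ in place of $\eps$ and $r=t-(1+\eps/4)g_\eta(x)$, gives $\PP_\eta(\tau_x>t)\le C_2e^{-c_2t/2}$. By Lemma \ref{lem_TV} and $(\mathcal C)$, the left-hand side of \eqref{eq_main} is at most
\[
2\|f\|_\infty\big(be^{-a\alpha t}+|V|\,C_2e^{-c_2t/2}\big).
\]
Since $|V|\le Ct^d$, this proves (i).

Under $\PP_{\eta^*}$, only sites of $\N^d\setminus\{0\}$ can be updated. They satisfy $g_{\eta^*}(x)\ge g(x)-1/v$, because the free sites of $\eta^*$ are the $e_i$. If $g(x)>(1+\eps)t$, Theorem \ref{thm_times} therefore gives $\PP_{\eta^*}(\tau_x\le t)\le Ce^{-cg(x)}$, with constants depending on $\eps$. Summing over these sites proves (ii).
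\end{proof}

\section{Proof of Corollaries \ref{cor_shape} and \ref{cor_cutoff}}\label{sec_cor}

\begin{proof}[Proof of Corollary \ref{cor_shape}]
The origin is the only free site of $\one$, so $g_\one=g$. The site $x$ is free at time $\theta_x\le\theta_x^0$. Lemma \ref{lem_void}(i), with $J$ a Poisson process on $[0,r]$, gives $\PP(\theta^0_x-\theta_x>r)\le p^{-1}e^{-\gamma r}$. By Theorem \ref{thm_times} and the Borel--Cantelli lemma, $\theta_x/g(x)$ and $\theta^0_x/g(x)$ tend to 1 as $|x|\to\infty$, in $L^1$ and almost surely. By continuity and homogeneity, $g(\lfloor u\rfloor)/g(u)\to1$ as $|u|\to\infty$. Since all these times are almost surely finite, the statements follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cutoff}]
(i) Every site that is free in $\one$ has a vanishing coordinate, so $T_L\ge g_\one(L,\dots,L)\ge cL$. For any $\eta$ and $x$ we have $g_\eta(x)\le g_\one(x)\le T_L$. Theorem \ref{thm_times} and Lemma \ref{lem_TV} then give $d_L((1+\eps)T_L)\le C_2|\Lambda_L|e^{-c_2T_L}$, which tends to 0.

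Let $x$ be such that $g_\one(x)=T_L$. Since the origin is free, $T_L\le g(x)$, so some coordinate $x_i$ is at least $vT_L\ge cL$. For $0\le j\le\sqrt L$, subadditivity gives $g_\one(x-je_i)\ge T_L-j/v$. By Theorem \ref{thm_times}, with $\PP_\one$-probability tending to 1 none of these sites is updated before time $(1-\eps)T_L$. Under $\mu$ they are all at one with probability at most $p^{\sqrt L}$. Hence $d_L((1-\eps)T_L)\to1$.

(ii) Let $\sigma$ be as in Lemma \ref{lem_CLT} and $F_m(t)=\PP(\theta_{me_1}\le t)$. Given the evolution of the origin, the $d$ axes are independent one-dimensional dynamics with source $Z_0$. Let $\rho(B)$ be the probability that $\tau_m\le t$ for the dynamics on $\{1,\dots,m\}$ started from $\one$ with source $B$ at site 1. By Lemma \ref{lem_dual}, $\rho$ is non-decreasing, and $\rho(\R_+)=F_{m-1}(t)$. Moreover, $Z_0$ is smallest when the origin starts at one. By Lemma \ref{lem_mono} and Jensen's inequality, for any $\eta$ and $1\le m\le L$,
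\begin{equation}\label{eq_axes}
F_m(t)^d\le\E_\one\big(\rho(Z_0)^d\big)\le\PP_\eta\Big(\max_i\tau_{me_i}\le t\Big),\qquad
\PP_\one\Big(\max_i\tau_{me_i}\le t\Big)\le F_{m-1}(t)^d.
\end{equation}
From now on, $t=L/v+s\sigma\sqrt L$.

For the lower bound, take $m=L-\lfloor L^{1/3}\rfloor$ and start from $\one$. If $\tau_{me_i}>t$ for some $i$, then the sites $me_i,\dots,Le_i$ are all at one at time $t$. Thus $d_L(t)\ge1-F_{m-1}(t)^d-dp^{L^{1/3}}$, which tends to $1-\Phi(s)^d$ by Lemma \ref{lem_CLT}.

For the upper bound, take
\[
\ell=\lfloor L^{2/3}\rfloor,\qquad m=L-\ell,\qquad t_1=t-L^{2/5},\qquad t_2=t_1-\ell/v-L^{2/5}.
\]
Then $F_m(t_2)\to\Phi(s)$. Let $\eta$ be arbitrary and $x\in\Lambda_L$. We distinguish two cases, and in both we use Proposition \ref{prop_conc} with a large fixed exponent.
\begin{itemize}
\item Suppose that $y=x-me_i\in\{0,\dots,\ell\}^d$ for some $i$. Then $\E(\theta_y)\le\ell/v+C$ by \eqref{eq_mean}, and the moments of $\theta_y-\E(\theta_y)$ are on the scale $L^{1/3}\log L$ at most. By Proposition \ref{prop_restart}, applied at time $\tau_{me_i}$,
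\[
\PP_\eta(\tau_{me_i}\le t_2,\ \tau_x>t_1)\le\PP\big(\theta_y+\cE>\ell/v+L^{2/5}\big)=o(L^{-d}).
\]
\item Otherwise, either the largest coordinate of $x$ is smaller than $m$, or the second largest exceeds $\ell$. Then $\E(\theta_x)\le L/v-c\ell+C$ by \eqref{eq_mean}, and the moments of $\theta_x-\E(\theta_x)$ are on the scale $L^{1/2}\log L$ at most. By Lemma \ref{lem_mono}, $\PP_\eta(\tau_x>t_1)\le\PP(\theta_x>t_1)=o(L^{-d})$.
\end{itemize}
These bounds are uniform in $x$ and $\eta$. Summing over $x$ and using \eqref{eq_axes} at time $t_2$, we get
\[
\max_\eta\PP_\eta\Big(\max_{x\in\Lambda_L}\tau_x>t_1\Big)\le1-\Phi(s)^d+o(1).
\]
The second bound of Lemma \ref{lem_TV}, with $r=L^{2/5}$, yields $\limsup_L d_L(t)\le1-\Phi(s)^d$.
\end{proof}

\end{document}
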